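\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{A lower bound for the sifting limit in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sifting limit of the two-dimensional sieve is at least $10/3$. The lower bound previously available was $2$, inherited from the parity example for the linear sieve, while the sieve of Diamond, Halberstam and Richert gives the upper bound $4.267$. In particular, no choice of sieve weights allows Brun's approach to twin primes to reach two prime factors in each of $n$ and $n+2$. We also show that the sifting limit exceeds $2$ in every dimension greater than $1$. The examples are obtained by superposing several weights $\theta^{\omega(n)}$, each modulated by a solution of a differential-difference equation.
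\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:1}

This paper concerns the range in which a sieve can give a positive lower bound. Let $g$ be a multiplicative function on the squarefree integers with $0\leqslant g(p)<1$. We say that $g$ has dimension $\kappa>0$ if
\begin{align}\label{eq:1}
\sum_{p<y}g(p)\log p=\kappa\log y+O(1)\qquad(y\geqslant2).
\end{align}
Put $P(z)=\prod_{p<z}p$ and $V(z)=\prod_{p<z}(1-g(p))$. A \emph{lower bound sieve of level $D$} is a real sequence $(\lambda_d)$, supported on the divisors $d\leqslant D$ of $P(z)$, such that
\[\lambda_1\leqslant1,\qquad \sum_{d|n}\lambda_d\leqslant0\quad(n\mid P(z),\ n>1).\]
The \emph{sifting limit} $\beta_\kappa$ is the infimum of those $s$ for which, given any $g$ of dimension $\kappa$, there are lower bound sieves of level $z^s$ with
\[\sum_d\lambda_dg(d)\gg V(z)\]
for all large $z$. The dimension is often defined by a one-sided inequality. That admits more functions $g$, so lower bounds for $\beta_\kappa$ remain valid under that convention.

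Finding $\beta_\kappa$ is one of the basic problems of sieve theory. It is known that $\beta_{1/2}=1$ and $\beta_1=2$; see W.B. Jurkat and H.-E. Richert \cite{JR}, H. Iwaniec \cite{Iw} and A. Selberg \cite{Se}. The inequality $\beta_1\geqslant2$ comes from Selberg's parity example, the sequence of integers with an even number of prime factors. No value of $\beta_\kappa$ is known for $\kappa>1$, where Selberg proposed the value $2\kappa$.

Most of the work in higher dimensions has been on upper bounds. In the case $\kappa=2$, which is that of the twin prime and Goldbach problems, N.C. Ankeny and H. Onishi \cite{AO} reached about $4.42$, and the sieve of H.G. Diamond, H. Halberstam and H.-E. Richert \cite{DHG} gives
\[\beta_2<4.267.\]
For large $\kappa$, Selberg \cite{Se} obtained $\beta_\kappa\leqslant2\kappa+\frac{19}{36}+o(1)$, and his method was worked out for small integral $\kappa$ by C.S. Franze \cite{Fr}.

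Much less is known in the other direction. There are lower bounds growing linearly with $\kappa$, due to Selberg \cite{Se} and Z. Brady \cite{Br}, the latter being $(2/e+o(1))\kappa$. In dimension two we know of no published lower bound beyond $\beta_2\geqslant\beta_1=2$.

This leaves a classical question undecided. The sequence $n(n+2)$, $n\leqslant X$, has dimension two and level of distribution $X^{1-\varepsilon}$. By sifting it, V. Brun \cite{Bru} showed that $n$ and $n+2$ infinitely often have at most nine prime factors each. To reach two prime factors each in this way, one has to sift up to $X^{1/3}$, which would be possible if $\beta_2<3$. Parity does not forbid this, since integers with at most two prime factors come in both parities. We show that it is nevertheless impossible.

\begin{theorem}\label{thm:1}
We have
\[\beta_2\geqslant\frac{10}{3}.\]
More precisely, let $g$ have dimension $2$ and let $0<s<10/3$. For every sufficiently large $z$ there are numbers $a_n\geqslant0$, indexed by $n\mid P(z)$, such that
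\begin{align}\label{eq:2}
a_1=0,\qquad\sum_{n\equiv0\,(\mathrm{mod}\,d)}a_n=g(d)\quad\text{for all }d\mid P(z),\ d\leqslant z^s.
\end{align}
\end{theorem}

Thus all the remainder terms vanish up to level $z^s$, and yet nothing survives the sieve. The first assertion follows from the second, because \eqref{eq:2} gives
\[\sum_d\lambda_dg(d)=\sum_{n>1}a_n\sum_{d|n}\lambda_d\leqslant0\]
for every lower bound sieve of level $z^s$. The obstruction also applies to sieves that distinguish the divisors of $n$ from those of $n+2$: one assigns each prime factor in the example independently to one of the two sides.

A simpler form of the construction works in every dimension above one. Let $f$ be the lower bound function of the linear sieve. It increases strictly from $0$ to $1$ on $[2,\infty)$, and equals $2e^\gamma s^{-1}\log(s-1)$ for $2\leqslant s\leqslant4$.

\begin{theorem}\label{thm:2}
Let $\kappa>1$, and define $s_\kappa>2$ by $f(s_\kappa)=1-\kappa^{-2}$. Then $\beta_\kappa\geqslant s_\kappa$. More precisely, if $g$ has dimension $\kappa$ and $0<s<s_\kappa$, then \eqref{eq:2} has a non-negative solution for every sufficiently large $z$.
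\end{theorem}

For example $\beta_{3/2}>2.46$, and $\beta_\kappa\geqslant2+(2e^{-\gamma}+o(1))(\kappa-1)$ as $\kappa\to1^+$.

We do not determine $\beta_2$, nor decide whether it equals $4$. The constant $10/3$ has been chosen to keep the verification short, and it is not the limit of the method.

\bigskip

\noindent{\bf Notation.} The letter $p$ always denotes a prime, $\mu$ is the M\"obius function, $\omega(n)$ counts the prime factors of a squarefree $n$, and $\gamma$ is Euler's constant. We write $\delta$ for the unit mass at $0$, $\mathbf{1}_I$ for the indicator function of $I$, and $*$ for additive convolution on $\mathbb{R}$. A function $h$ is identified with the measure $h(x)\,\ud x$, and inequalities between functions and measures are understood in this sense.

\bigskip

\section{Outline of the proof}\label{sec:2}

We start from the sequence in which different primes divide $n$ independently. To it we add a signed perturbation that cannot be seen at level $z^s$ and that cancels the term $n=1$. The difficulty is to keep all the other terms non-negative.

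As in the examples of Selberg \cite{Se}, K. Ford \cite{Fo}, and Ford and J. Maynard \cite{FM}, the perturbation depends on the number and the sizes of the prime factors. Relative to the independent sequence, ours is a sum of terms of the shape
\[\Big(\frac{\theta}{\kappa}\Big)^{\omega(n)}w_\theta\Big(s-\frac{\log n}{\log z}\Big),\qquad|\theta|\leqslant\kappa.\]
The parity example corresponds to $\theta=\pm1$ and $\kappa=1$. In dimension two we use $\theta=\pm2$ together with $\theta=\pm1$. The terms with $\theta=\pm1$ act with full strength at $n=1$, but they are damped by $2^{-\omega(n)}$ elsewhere, so we can afford a large multiple of them.

We first say which $w_\theta$ are allowed. For $0<\varepsilon<1$, let $\m_\varepsilon$ be the measure $\ud x/x$ on $(\varepsilon,1]$, and put
\[P_{\theta,\varepsilon}=\sum_{j\geqslant0}\frac{\theta^j}{j!}\,\m_\varepsilon^{*j}.\]
Let $w$ be the sum of a multiple of $\delta$ and a measurable function on $\mathbb{R}$ that is $O(1+|x|)$. We call $w$ \emph{$\theta$-null} if, for every $A>0$,
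\[(P_{\theta,\varepsilon}*w)(x)\ll\varepsilon^A\qquad(\varepsilon\to0),\]
uniformly on compact subsets of $(0,\infty)$. The $\theta$-null measures form a vector space.

\begin{proposition}\label{prop:1}
Let $g$ have dimension $\kappa$. Let $\theta$ run over a finite set of non-zero real numbers with $|\theta|\leqslant\kappa$, let $w_\theta$ be $\theta$-null, and put
\[\nu_k=\sum_\theta\theta^kw_\theta\qquad(k\geqslant0).\]
Suppose that, for some $\sigma>\eta>0$,
\begin{align}
\nu_k&\geqslant-\kappa^k&&\text{on }(\sigma-\eta-k,\sigma)\text{ for every }k\geqslant1,\label{eq:3}\\
\nu_0&\leqslant-1-\eta&&\text{on }(\sigma-\eta,\sigma).\label{eq:4}
\end{align}
Then, for $0<s<\sigma$ and all sufficiently large $z$, the system \eqref{eq:2} has a non-negative solution.
\end{proposition}

To produce null measures, let $\m$ be the measure $\ud x/x$ on $(1,\infty)$, and write
\[U_\theta=\sum_{j\geqslant0}\frac{\theta^j}{j!}\,\m^{*j}=\delta+B_\theta,\]
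where $B_\theta$ is a function vanishing for $x\leqslant1$. We also define
\[\xi(x)=U_{-2}([0,x]),\qquad\Xi(x)=\int_0^x\xi(t)\,\ud t\qquad(x>0),\]
with $\xi(x)=\Xi(x)=0$ for $x\leqslant0$. For a measure $w$, we denote by $\overline{w}$ the function
\[\overline{w}(x)=\tfrac32\,w\big([x,x+\tfrac23]\big).\]

\begin{proposition}\label{prop:2}
The following measures are $\theta$-null:
\[\begin{array}{ll}
\theta=1:\quad e^\gamma U_1-1;\qquad&\theta=-1:\quad U_{-1};\\[1mm]
\theta=2:\quad e^{2\gamma}U_2-(x+2);\qquad&\theta=-2:\quad U_{-2},\ \ \xi,\ \ \Xi.
\end{array}\]
Here $1$ and $x+2$ are functions on the whole real line. Moreover, if $w$ is $\theta$-null, then so is $\overline{w}$.
\end{proposition}

In dimension two we choose
\begin{equation}\label{eq:5}
\begin{aligned}
w_2&=\tfrac14\big(e^{2\gamma}U_2-(x+2)\big),&\qquad w_{-2}&=-\tfrac14e^{2\gamma}U_{-2}+\tfrac12\xi-\tfrac14\Xi,\\
w_1&=\tfrac52e^\gamma\big(U_1-\overline{U_1}\big),&w_{-1}&=\tfrac52e^\gamma\big(U_{-1}+\overline{U_{-1}}\big).
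\end{aligned}
\end{equation}
Each $w_\theta$ is $\theta$-null by Proposition \ref{prop:2}. For $w_1$, note that the constant function $1$ is its own average.

\begin{proposition}\label{prop:3}
With the choice \eqref{eq:5}, the inequality $\nu_k\geqslant-2^k$ holds on
\[(0,\tfrac{10}3)\ \text{ for }k=1,3,\qquad(1,\tfrac{10}3)\ \text{ for }k=2,\qquad(-\infty,\tfrac{10}3)\ \text{ for }k\geqslant4.\]
Near $10/3$ the measure $\nu_0$ is a continuous function, and $\nu_0(10/3)<-1.01$.
\end{proposition}

Proposition \ref{prop:3} gives \eqref{eq:3} and \eqref{eq:4} with $\kappa=2$, $\sigma=10/3$ and $\eta$ sufficiently small. Theorem \ref{thm:1} therefore follows from Proposition \ref{prop:1}.

For Theorem \ref{thm:2}, put
\begin{align}\label{eq:6}
F=e^\gamma(B_1-B_{-1}),\qquad f=e^\gamma(B_1+B_{-1}).
\end{align}
These functions vanish for $x\leqslant1$. For $x>1$ they are the usual functions of the linear sieve (see Section \ref{sec:3}), so that by \cite{JR}
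\begin{align}\label{eq:7}
0\leqslant f(x)<1<F(x)\qquad(x>1).
\end{align}
Take $\sigma$ with $\max(2,s)<\sigma<s_\kappa$, and
\[w_1=\kappa^2(e^\gamma U_1-1),\qquad w_{-1}=\kappa^2e^\gamma U_{-1}.\]
Then $\nu_k=\kappa^2(2e^\gamma\delta+f-1)$ for even $k$, and $\nu_k=\kappa^2(F-1)$ for odd $k$. Hence $\nu_k\geqslant-\kappa^2\geqslant-\kappa^k$ everywhere for $k\geqslant2$. Also $\nu_1\geqslant0$ on $(1,\infty)$, and $\nu_0(\sigma)=\kappa^2(f(\sigma)-1)<-1$. Thus \eqref{eq:3} and \eqref{eq:4} hold for small $\eta$, and Theorem \ref{thm:2} follows from Propositions \ref{prop:1} and \ref{prop:2}.

\bigskip

\section{The functions of Buchstab and Dickman}\label{sec:3}

\subsection{Explicit formulas}
Multiplication by $x$ is a derivation with respect to convolution. Hence $xU_\theta=\theta\,\mathbf{1}_{(1,\infty)}*U_\theta$, that is,
\begin{align}\label{eq:8}
xB_\theta(x)=\theta\,U_\theta([0,x-1])\qquad(x>1).
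\end{align}
This equation is solved by the standard iterated integrals (compare \cite[Section 4]{Fr}). Let $K_j(x)=0$ for $x\leqslant j$, and
\[K_0(x)=1\quad(x>0),\qquad K_j(x)=\int_j^xK_{j-1}(t-1)\frac{\ud t}{t}\quad(x>j\geqslant1).\]
In particular $K_1(x)=\log x$ for $x>1$. For $x>0$ we then have
\begin{align}\label{eq:9}
U_\theta([0,x])=\sum_{j\geqslant0}\theta^jK_j(x),\qquad B_\theta(x)=\frac1x\sum_{j\geqslant0}\theta^{j+1}K_j(x-1).
\end{align}
It follows that
\begin{align}\label{eq:10}
xF(x)=2e^\gamma\sum_{j\text{ even}}K_j(x-1),\qquad xf(x)=2e^\gamma\sum_{j\text{ odd}}K_j(x-1).
\end{align}
So $xF(x)=2e^\gamma$ and $f(x)=0$ on $(1,2]$, while $(xF(x))'=f(x-1)$ and $(xf(x))'=F(x-1)$ for $x>2$. These are the defining equations of the linear sieve functions.

For $\theta=-2$, equation \eqref{eq:8} reads
\begin{align}\label{eq:11}
x\xi'(x)=-2\xi(x-1)\qquad(x>1).
\end{align}
Integrating, we obtain
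\begin{align}\label{eq:12}
\Xi(x)=x\xi(x)+2\Xi(x-1)\qquad(x\in\mathbb{R}).
\end{align}

\subsection{Behaviour at infinity}

\begin{lemma}\label{lm:1}
For $x>0$ we have
\[B_1(x)=e^{-\gamma}+O(e^{-x}),\qquad B_2(x)=e^{-2\gamma}(x+2)+O(e^{-x}),\]
and each of $B_{-1}(x)$, $B_{-2}(x)$, $\xi(x)$, $\Xi(x)$ is $O(e^{-x})$.
\end{lemma}

\proof By \eqref{eq:8}, $B_1$ is Buchstab's function and $B_{-1}$ is the derivative of Dickman's function. It is classical that $B_1(x)-e^{-\gamma}$ and $B_{-1}(x)$ are $O(e^{-Ax})$ for every $A>0$; see \cite[Chapters III.5 and III.6]{Te}.

Since $U_{2\theta}=U_\theta*U_\theta$, we have $B_{2\theta}=2B_\theta+B_\theta*B_\theta$. Therefore
\[B_{-2}(x)\ll e^{-2x},\qquad B_2(x)=e^{-2\gamma}x+C+O(e^{-2x})\]
for some constant $C$. Inserting the second formula in \eqref{eq:8} gives
\[e^{-2\gamma}x^2+Cx=e^{-2\gamma}(x-1)^2+2Cx+O(1),\]
so $C=2e^{-2\gamma}$.

Next, \eqref{eq:8} gives $\xi(x)=-\frac12(x+1)B_{-2}(x+1)\ll e^{-x}$. Hence $\Xi(x)=L+O(e^{-x})$ for some constant $L$. By \eqref{eq:12} we have $L=2L$, and so $L=0$.
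\endproof

\subsection{Numerical values}
Apart from logarithms and the constants $e^\gamma=1.78107\ldots$ and $e^{2\gamma}=3.17221\ldots$, we need only four numerical integrals:
\begin{equation}\label{eq:13}
\begin{aligned}
K_2(\tfrac73)&\approx0.02267,&\qquad K_2(\tfrac{10}3)&\approx0.22844,\\
K_3(\tfrac{10}3)&\approx0.00082,&K_3(4)&\approx0.01489.
\end{aligned}
\end{equation}
In each case the error is less than $2\cdot10^{-5}$. From \eqref{eq:9} and \eqref{eq:12} we get, with errors less than $5\cdot10^{-4}$,
\begin{equation}\label{eq:14}
\begin{aligned}
\xi(\tfrac73)&=1-2\log\tfrac73+4K_2(\tfrac73)\approx-0.6039,\\
\xi(\tfrac{10}3)&=1-2\log\tfrac{10}3+4K_2(\tfrac{10}3)-8K_3(\tfrac{10}3)\approx-0.5007,\\
\Xi(\tfrac73)&=\tfrac73\xi(\tfrac73)+\tfrac83(1-2\log\tfrac43)+\tfrac43\approx1.0565.
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:2}
We have $-1<\xi\leqslant1$ on $(0,\frac{10}3]$, and
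\[\xi<-0.38\ \text{ on }[2,\tfrac73],\qquad\xi<-0.49\ \text{ on }[\tfrac73,\tfrac{10}3].\]
Moreover, $1\leqslant\Xi(x)\leqslant\min(x,1.3)$ for $1\leqslant x\leqslant\frac73$.
\end{lemma}

\proof We have $\xi=1$ on $(0,1]$ and $\xi(x)=1-2\log x$ on $[1,2]$. Thus $\xi$ is positive on $(0,\sqrt e)$ and vanishes at $\sqrt e$. By \eqref{eq:11}, it decreases on $[1,1+\sqrt e]$, and hence increases on $[1+\sqrt e,\frac{10}3]$. Its minimum satisfies
\[\xi(1+\sqrt e)\geqslant1-2\log(1+\sqrt e)>-1.\]
The upper bounds for $\xi$ now follow from $\xi(2)=1-2\log2<-0.38$ and \eqref{eq:14}.

Since $\xi\leqslant1$, we have $\Xi(x)\leqslant x$. The function $\Xi$ increases from $\Xi(1)=1$ to $\Xi(\sqrt e)=2(\sqrt e-1)<1.3$, and then decreases to $\Xi(\frac73)>1$.
\endproof

\begin{lemma}\label{lm:3}
We have $\overline{F}(x)<3$ for $x\leqslant1$, and
\[x\overline{F}(x)<3.134\ \text{ on }[1,\tfrac73],\qquad x\overline{F}(x)<3.5\ \text{ on }[1,\tfrac{10}3].\]
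Moreover, $\overline{F}(\frac{10}3)>1.049$.
\end{lemma}

\proof Since $F$ is non-negative and vanishes for $x\leqslant1$, we have
\[\overline{F}(x)\leqslant\overline{F}(1)=3e^\gamma\log\tfrac53<3\qquad(x\leqslant1).\]
By \eqref{eq:10}, $xF(x)$ is non-decreasing for $x>1$. Hence so is
\[x\overline{F}(x)=\frac32\int_0^{2/3}\frac{x}{x+t}\cdot(x+t)F(x+t)\,\ud t.\]
It remains to evaluate at the endpoints. We have $\frac73\overline{F}(\frac73)=7e^\gamma\log\frac97<3.134$, and by \eqref{eq:13} the number
\[\overline{F}(\tfrac{10}3)=3e^\gamma\big(\log\tfrac65+K_3(4)-K_3(\tfrac{10}3)\big)\]
lies strictly between $1.049$ and $1.05$.
\endproof

\bigskip

\section{Proof of Proposition \ref{prop:1}: From measures to sequences}

\subsection{Smoothing}
Fix a continuous function $\psi\geqslant0$ of integral $1$, with compact support in the open interval $(\max(s,\sigma-\eta),\sigma)$. Put
\[W_\theta(u)=\int\psi(u+x)\,w_\theta(\ud x).\]
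This function is continuous and $O(1+|u|)$. From \eqref{eq:3} and \eqref{eq:4} we obtain
\begin{align}\label{eq:15}
\sum_\theta\theta^kW_\theta(u)\geqslant-\kappa^k\quad(k\geqslant1,\ 0\leqslant u\leqslant k),\qquad\sum_\theta W_\theta(0)\leqslant-1-\eta.
\end{align}
For $0\leqslant u\leqslant s$, the support of $x\mapsto\psi(u+x)$ lies in a fixed compact subset of $(0,\infty)$. Since $w_\theta$ is $\theta$-null, we have, uniformly for such $u$,
\begin{align}\label{eq:16}
\int W_\theta(u+v)\,P_{\theta,\varepsilon}(\ud v)=\int\psi(u+x)\,(P_{\theta,\varepsilon}*w_\theta)(\ud x)\ll\varepsilon^{\kappa+1}.
\end{align}
In the rest of this section, implied constants do not depend on $\varepsilon$ or $z$, and $o(1)$ refers to $z\to\infty$ with $\varepsilon$ fixed.

\subsection{An approximate solution}
Let $Q$ be the product of the primes in $[z^\varepsilon,z)$. For $n\mid Q$ write $u_n=\log n/\log z$, so that $0\leqslant u_n\leqslant\omega(n)$, and define
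\[b_n=g(n)\sum_\theta\Big(\frac\theta\kappa\Big)^{\omega(n)}W_\theta(u_n).\]
By \eqref{eq:15},
\begin{align}\label{eq:17}
b_n\geqslant-g(n)\quad(n>1),\qquad b_1\leqslant-1-\eta.
\end{align}
For $d\mid Q$ with $d\leqslant z^s$, we have $\sum_{d|n|Q}b_n=g(d)r_d$, where
\begin{align}\label{eq:18}
r_d=\sum_\theta\Big(\frac\theta\kappa\Big)^{\omega(d)}\sum_{m|Q/d}g(m)\Big(\frac\theta\kappa\Big)^{\omega(m)}W_\theta(u_d+u_m).
\end{align}

We evaluate the inner sum. By \eqref{eq:1} and partial summation, the measure with mass $g(p)/\kappa$ at $u_p$ for each $p\mid Q$ converges weakly to $\m_\varepsilon$ as $z\to\infty$. Also \eqref{eq:1} implies $g(p)\ll1/\log p$, so $\max_{p|Q}g(p)=o(1)$.

Fix $j$, and write the terms with $\omega(m)=j$ as $1/j!$ times a sum over $j$-tuples of primes. Since $\omega(d)\leqslant s/\varepsilon$, we may drop the conditions that these primes be distinct and prime to $d$ at a cost of $o(1)$. These terms therefore contribute
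\[\frac{\theta^j}{j!}\int W_\theta(u_d+v)\,\m_\varepsilon^{*j}(\ud v)+o(1).\]
This is uniform in $d$, because $W_\theta$ is uniformly continuous on $[0,s+j]$. The same terms are also
\[\ll\frac{j+1}{j!}\Big(\sum_{p|Q}g(p)\Big)^j,\qquad\text{where }\sum_{p|Q}g(p)=\kappa\log\frac1\varepsilon+o(1).\]
So we may sum over $j$ by dominated convergence. The inner sum in \eqref{eq:18} is thus the left side of \eqref{eq:16} at $u=u_d$, up to $o(1)$. As $|\theta|\leqslant\kappa$, we conclude that
\begin{align}\label{eq:19}
r_d\ll\varepsilon^{\kappa+1}\qquad(d\mid Q,\ d\leqslant z^s),
\end{align}
once $z$ is large in terms of $\varepsilon$.

\subsection{Removing the error}
For $n\mid Q$ put
\[c_n=\sum_{\substack{n|d|Q\\d\leqslant z^s}}\mu(d/n)g(d)r_d.\]
By M\"obius inversion, $\sum_{d|n|Q}c_n=g(d)r_d$ for all $d\mid Q$ with $d\leqslant z^s$. Hence
\begin{align}\label{eq:20}
\sum_{d|n|Q}(b_n-c_n)=0\qquad(d\mid Q,\ d\leqslant z^s).
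\end{align}
On the other hand, \eqref{eq:19} gives
\[c_n\ll\varepsilon^{\kappa+1}g(n)\prod_{p|Q}(1+g(p))\ll\varepsilon g(n).\]
We now fix $\varepsilon$ so small that $|c_n|\leqslant\frac12\eta g(n)$ for all large $z$. Put $T=c_1-b_1$. By \eqref{eq:17}, we have $T\geqslant1+\frac12\eta$, and $b_n-c_n\geqslant-(1+\frac12\eta)g(n)$ for $n>1$. Consequently
\begin{align}\label{eq:21}
\frac{b_n-c_n}{T}\geqslant-g(n)\quad(n\mid Q),\qquad\frac{b_1-c_1}{T}=-1.
\end{align}

\subsection{Conclusion}
Let $h$ be multiplicative with $h(p)=g(p)/(1-g(p))$. Then $h\geqslant g$, and
\begin{align}\label{eq:22}
V(z)\sum_{d|n|P(z)}h(n)=g(d)\qquad(d\mid P(z)).
\end{align}
Write each divisor of $P(z)$ as $mn$ with $m\mid P(z)/Q$ and $n\mid Q$, and set
\[a_{mn}=V(z)h(m)\Big(h(n)+\frac{b_n-c_n}{T}\Big).\]
By \eqref{eq:21}, these numbers are non-negative and $a_1=0$. Let $d\mid P(z)$ with $d\leqslant z^s$, and sum $a_{mn}$ over the multiples of $d$. The terms $b_n-c_n$ contribute nothing, by \eqref{eq:20} applied to $(d,Q)$. The remaining terms give $g(d)$, by \eqref{eq:22}. This proves \eqref{eq:2}, and with it Proposition \ref{prop:1}.

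\bigskip

\section{Proof of Proposition \ref{prop:2}: Null measures}

The measure $\m_\varepsilon+\m$ is $\ud x/x$ on $(\varepsilon,\infty)$, which is the image of $\m$ under $x\mapsto\varepsilon x$. Hence $P_{\theta,\varepsilon}*U_\theta$ is the image of $U_\theta$ under the same map. In particular,
\begin{align}\label{eq:23}
(P_{\theta,\varepsilon}*U_\theta)(x)=\frac1\varepsilon B_\theta\Big(\frac x\varepsilon\Big)\qquad(x>0).
\end{align}
Integrating the measure $P_{-2,\varepsilon}*U_{-2}$ once and twice, we also get
\[(P_{-2,\varepsilon}*\xi)(x)=\xi\Big(\frac x\varepsilon\Big),\qquad(P_{-2,\varepsilon}*\Xi)(x)=\varepsilon\,\Xi\Big(\frac x\varepsilon\Big).\]
The assertions for $\theta=-1$ and $\theta=-2$ now follow from Lemma \ref{lm:1}.

The measure $P_{\theta,\varepsilon}$ has total mass $\varepsilon^{-\theta}$ and first moment $\theta(1-\varepsilon)\varepsilon^{-\theta}$. Therefore
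\[P_{1,\varepsilon}*1=\frac1\varepsilon,\qquad P_{2,\varepsilon}*(x+2)=\frac{x+2-2(1-\varepsilon)}{\varepsilon^2}=\frac1\varepsilon\Big(\frac x\varepsilon+2\Big).\]
Comparing with \eqref{eq:23} and Lemma \ref{lm:1}, we see that both
\[P_{1,\varepsilon}*(e^\gamma U_1-1)\quad\text{and}\quad P_{2,\varepsilon}*\big(e^{2\gamma}U_2-(x+2)\big)\]
are $O(\varepsilon^{-1}e^{-x/\varepsilon})$ for $x>0$. This settles the cases $\theta=1$ and $\theta=2$.

Finally, $(P_{\theta,\varepsilon}*\overline{w})(x)$ is the average of $P_{\theta,\varepsilon}*w$ over $[x,x+\frac23]$. So $\overline{w}$ is $\theta$-null whenever $w$ is. The proof of Proposition \ref{prop:2} is complete.

\bigskip

\section{Proof of Proposition \ref{prop:3}: Positivity}

\subsection{Separating the parities}
We work on $x<4$. By \eqref{eq:12},
\[\tfrac12\xi(x)-\tfrac14\Xi(x)=\tfrac14(2-x)\xi(x)-\tfrac12\Xi(x-1).\]
Using this together with \eqref{eq:5}, \eqref{eq:6} and \eqref{eq:9}, we find
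\begin{align}\label{eq:24}
2^k+\nu_k=\begin{cases}
5e^\gamma\delta+2^kG_++H_+,&k\text{ even},\\
2^{k-1}e^{2\gamma}\delta+2^kG_-+H_-,&k\text{ odd},
\end{cases}
\end{align}
where
\begin{align*}
G_+(x)&=\frac{2-x}{4}\big(1+\xi(x)\big)-\frac12\Xi(x-1)+\frac{e^{2\gamma}}{x}\big(K_0(x-1)+4K_2(x-1)\big),\\
G_-(x)&=\frac{2-x}{4}\big(1-\xi(x)\big)+\frac12\Xi(x-1)+\frac{2e^{2\gamma}}{x}K_1(x-1),\\
H_+(x)&=\frac52\big(f(x)-\overline{F}(x)\big),\\
H_-(x)&=\frac52\big(F(x)-\overline{f}(x)\big)-\frac{15}{2}e^\gamma\,\mathbf{1}_{(-2/3,0)}(x).
\end{align*}
The point masses in \eqref{eq:24} are positive, so it suffices to examine the functions.

\subsection{Odd $k$}
For $0<x\leqslant2$, every term of $G_-(x)$ is non-negative. For $2<x<\frac{10}3$, Lemma \ref{lm:2} gives
\[G_-(x)\geqslant\frac{3-x}{2}+\frac{2e^{2\gamma}\log(x-1)}{x}.\]
This is clearly positive for $x\leqslant3$. For $x>3$, the first term exceeds $-\frac16$ and the second exceeds $1$. Thus $G_-\geqslant0$ on $(0,\frac{10}3)$.

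Next, $H_-$ vanishes on $(0,1)$, and it is positive for $x>1$ by \eqref{eq:7}. Hence $\nu_k\geqslant-2^k$ on $(0,\frac{10}3)$ for every odd $k$.

For $x<0$ we have $G_-(x)=(2-x)/4\geqslant\frac12$ and $H_-(x)\geqslant-\frac{15}2e^\gamma>-14$. So $2^kG_-+H_->0$ there as soon as $k\geqslant5$.

\subsection{Even $k\geqslant2$}
We have $G_+(x)=(2-x)/4$ for $x<0$, and $G_+(x)=1-x/2$ for $0<x<1$. Thus $G_+\geqslant\frac12$ for $x<1$, while $H_+>-\frac{15}2$ there by Lemma \ref{lm:3}. This gives $2^kG_++H_+>0$ for $x<1$ and $k\geqslant4$.

For $1<x<\frac{10}3$ we have $H_+(x)<0$ by \eqref{eq:7}. It is therefore enough to show that $4G_++H_+\geqslant0$, since this forces $G_+\geqslant0$ and so covers every $k\geqslant2$. Put $\Delta(x)=x\big(G_+(x)+\frac14H_+(x)\big)$. Dropping the term $K_2$ and using \eqref{eq:10}, we get
\[\Delta(x)\geqslant e^{2\gamma}-\frac58x\overline{F}(x)+\frac54e^\gamma K_1(x-1)-x\Big(\frac12\Xi(x-1)+\frac{x-2}{4}\big(1+\xi(x)\big)\Big).\]
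Here $e^{2\gamma}>3.172$ and $\frac54e^\gamma>2.226$. We apply Lemmas \ref{lm:2} and \ref{lm:3} in three ranges.

For $1<x\leqslant2$, the last bracket is at most $\frac12$, and so
\[\Delta(x)\geqslant3.172-1.959-1>0.\]

For $2\leqslant x\leqslant\frac73$, we use $\Xi(x-1)\leqslant x-1$ and $1+\xi(x)<0.62$. This gives
\[\Delta(x)\geqslant1.213+2.226\log(x-1)-x\big(0.5+0.66(x-2)\big).\]
The right side is concave. It exceeds $0.21$ at $x=2$ and $0.17$ at $x=\frac73$, so it is positive throughout.

For $\frac73\leqslant x<\frac{10}3$, we use $\Xi(x-1)\leqslant1.3$ and $1+\xi(x)<0.51$. This gives
\[\Delta(x)\geqslant0.984+2.226\log(x-1)-x\big(0.65+0.13(x-2)\big).\]
Again the right side is concave. It exceeds $0.006$ at $x=\frac73$ and $0.12$ at $x=\frac{10}3$, so it too is positive throughout.

\subsection{The case $k=0$}
The functions $G_+$ and $H_+$ are continuous near $10/3$. By \eqref{eq:13} and \eqref{eq:14},
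\begin{align*}
G_+(\tfrac{10}3)&=\tfrac3{10}e^{2\gamma}\big(1+4K_2(\tfrac73)\big)-\tfrac13\big(1+\xi(\tfrac{10}3)\big)-\tfrac12\Xi(\tfrac73)\\
&<1.039-0.166-0.528=0.345.
\end{align*}
Also $f(\frac{10}3)=\frac35e^\gamma\log\frac73<0.9055$, so Lemma \ref{lm:3} gives
\[H_+(\tfrac{10}3)<\tfrac52(0.9055-1.049)<-0.358.\]
By \eqref{eq:24} we conclude that
\[1+\nu_0(\tfrac{10}3)=G_+(\tfrac{10}3)+H_+(\tfrac{10}3)<-0.013.\]
Proposition \ref{prop:3} follows.

\bigskip

\end{document}
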